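\documentclass[11pt, reqno, letterpaper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem*{question}{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hess}{\mathrm{Hess}\,}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The dimension of Brascamp--Lieb type problems]{Hessian at the maximizer and the dimension of Brascamp--Lieb type problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X_1,\dots,X_n$ be standard Gaussian vectors in $\R^N$ with arbitrary mutual correlations, and let $B\ge0$ be any continuous function. We prove that the sharp estimate of $\E B(u_1(X_1),\dots,u_n(X_n))$ in terms of the means of the $u_j$ is the same for all $N\ge n$. No concavity of $B$ is assumed. As applications we find the sharp constant in Talagrand's convolution inequality in Gauss space, and we reduce the number of samples needed in non-interactive simulation from exponential to polynomial in the accuracy.
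\end{abstract}
\maketitle

\section{Introduction}

\subsection{Brascamp--Lieb inequality in Gauss space}
Let $a_1,\dots,a_n$ be unit vectors in $\R^k$, and let $c_j>0$ satisfy $\sum c_j\,a_j\otimes a_j=I$. The geometric form of the Brascamp--Lieb inequality \cite{BL} reads
\[
\int_{\R^k}\prod_{j=1}^n u_j(\langle a_j,x\rangle)^{c_j}\,dx\le\prod_{j=1}^n\Big(\int_\R u_j\Big)^{c_j},\qquad u_j\ge0 .
\]
It remains true for functions of $N$ variables. Let $G$ be a $k\times N$ matrix with independent standard Gaussian entries, and put $X_j=a_j^*G\in\R^N$. After we divide each $u_j$ by the Gaussian density, the inequality becomes
\[
\E\prod_{j=1}^n u_j(X_j)^{c_j}\le\prod_{j=1}^n\big(\E u_j(X_j)\big)^{c_j}.
\]

Ivanisvili and Volberg \cite{IV1} replaced the product of powers by a general function $B$ and asked for the sharp estimate in terms of the integrals of the $u_j$. They showed that the heat flow method of \cite{CLL,BCCT} gives the answer for homogeneous $B$ satisfying a concavity condition of the form
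\begin{equation}\label{conc}
\Sigma\bullet\Hess B\le0 .
\end{equation}
Here $\bullet$ is the Hadamard product, and in our normalization $\Sigma=\{\langle a_i,a_j\rangle\}$. In Gauss space the same condition characterizes the functions $B$ for which constant $u_j$ are extremal; see \cite{MN,Nee,Led,IV2}.

Much less is known when \eqref{conc} fails. For Lebesgue measure, O'Neill \cite{ON} described the functions $B$ for which an estimate holds with some constant, and showed that extremizers need not be Gaussian. In Gauss space the main sharp results concern sets. By Borell's theorem \cite{Bo} and its extensions \cite{IM,Nee}, if all entries of $\Sigma$ are nonnegative, then parallel half-spaces maximize the probability that $X_j\in E_j$ for all $j$, among sets of given measures. These proofs use both the signs of $\Sigma$ and the special form of $B$. In general the optimal functions might use more and more variables as $N$ grows. So the Gaussian form of the problem in \cite{IV1} is the following.

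\begin{question}
For arbitrary $B$ and $\Sigma$, what is the best estimate of $\E B(u_1(X_1),\dots,u_n(X_n))$ in terms of the numbers $\E u_j(X_j)$ that holds in all dimensions?
\end{question}

We show that it is always the best estimate in dimension $n$. We allow maps of any rank. Let $L_j:\R^k\to\R^{d_j}$ be linear with $L_jL_j^*=I$, and put
\[
X_j=L_jG\in\R^{d_j\times N},\qquad \Sigma_{ij}=L_iL_j^*,\qquad D=d_1+\dots+d_n .
\]
Every positive semidefinite $D\times D$ matrix $\Sigma$ with identity diagonal blocks arises in this way. We also allow smoothing by the Ornstein--Uhlenbeck operator
\[
Tu(x)=T_\eta u(x)=\E\, u\big(\eta x+\sqrt{1-\eta^2}\,Y\big),\qquad 0<\eta\le1,
\]
where $Y$ is standard Gaussian. The Question corresponds to $\eta=1$ and $D=n$. Define
\[
\Lambda_N(m)=\sup\Big\{\E B\big(Tu_1(X_1),\dots,Tu_n(X_n)\big):\ u_j\ge0,\ \E u_j(X_j)=m_j\Big\}.
\]

\begin{theorem}\label{main}
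Let $B\ge0$ be continuous on $\R^n_+$, let $0<\eta\le1$, and let all $m_j>0$. Then $\Lambda_N(m)=\Lambda_D(m)$ for every $N\ge D$.
\end{theorem}

Theorem \ref{main} comes from a statement about vector-valued functions with arbitrary constraints, Theorem \ref{general}, in which the number of variables is optimal. Section \ref{use} gives three consequences.

For $n=D=1$, every distributional estimate for $Tu$ in terms of $\E u$ reduces to the real line. This gives a short proof of the Gaussian case of Talagrand's convolution conjecture \cite{Tal}, due to Eldan and Lee \cite{EL} and Lehec \cite{Leh}. The proof also gives the sharp constant (Theorem \ref{tal}).

For functions with finitely many values, the set of all possible joint laws of the $f_j(X_j)$ stops growing at an explicit dimension (Theorem \ref{laws}). In particular, for nonsingular $\Sigma$, extremal problems for $n$ events are solved by subsets of $\R^n$, whatever the signs of the correlations.

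On products of finite probability spaces, a number of samples polynomial in $1/\delta$ gives every attainable joint law within $\delta$ (Theorem \ref{finite}). For two functions, a finite bound was proved by Ghazi, Kamath and Sudan \cite{GKS} for binary outputs and by De, Mossel and Neeman \cite{DMN2} in general. The best bound we know of, due to Ghazi, Kamath and Raghavendra \cite{GKR}, is exponential in a power of $1/\delta$.

The closest earlier work concerns two vectors and bilinear functionals. De, Mossel and Neeman \cite{DMN1} showed that nearly optimal partitions exist in a dimension depending on the accuracy. Heilman and Tarter \cite{HT1,HT2} obtained exact dimension bounds for partitions and for joint laws, and \cite{HNPTW} treats ball-valued functions. These three papers test the second variation with translations, an idea that comes from the study of Gaussian perimeter \cite{CM,MR,BBJ,MiN}. We use this idea too. We add two things. An entropy term makes the maximizers smooth for every $B$. A trace identity (Lemma \ref{identity}) replaces the bilinear structure and applies to any number of functions and any $\Sigma$.

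We do not obtain a closed formula for $\Lambda_D$ in general. We also do not treat general $B$ for Lebesgue measure, where derivatives commute with the heat flow and the gain in Lemma \ref{reduction} disappears.

\subsection{Hessian at the maximizer}
Let $S_1,\dots,S_n$ be finite sets and $S=\prod S_j$. Let $\Delta_j\subset\R^{S_j}$ be the simplex of probability vectors, and $\Delta=\prod\Delta_j$. For use in Subsection \ref{secfinite} we allow side information. This is a random vector $W=(W_1,\dots,W_n)$ with finitely many values, independent of $G$; it may be taken constant until then.

A \emph{tuple in dimension $N$} is $f=(f_1,\dots,f_n)$, where $f_j(w,x)\in\Delta_j$ is a measurable function of a value $w$ of $W_j$ and of $x\in\R^{d_j\times N}$. The operator $T$ acts on $x$. Inside expectations $f_j$ and $Tf_j$ are evaluated at $(W_j,X_j)$. For $F\in C(\Delta)$ write
\[
F[f]=\E F(Tf_1,\dots,Tf_n).
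\]

We use standard properties of $T$. It is self-adjoint in Gaussian $L^2$, it preserves means, and $\partial T=\eta T\partial$ for every directional derivative $\partial$. If $\eta<1$, then $T$ is compact on $L^2$, and for $|u|\le1$ the derivatives of $Tu$ of order $l$ are $O((1-\eta^2)^{-l/2})$. Tuples in a fixed dimension form a weakly compact subset of $L^2$. For $\eta<1$, compactness of $T$ makes $F[f]$ weakly continuous on this set.

Fix $B,F_1,\dots,F_r\in C(\Delta)$. Let $r_j$ be the number of the functions $F_l$ that depend on the $j$-th variable, and put
\begin{equation}\label{N0}
N_0=\sum_{j=1}^n d_jr_j .
\end{equation}
In the next three lemmas $\eta<1$, and $B$ and the $F_l$ are polynomials. Fix $N$, numbers $c_l$ and $\eps>0$. We maximize
\[
J(f)=B[f]-\frac1{2\eps}\sum_{l=1}^r\big(F_l[f]-c_l\big)^2+\eps\sum_{j=1}^n\E H(f_j),
\]
where $H(p)=-\sum_a p_a\log p_a$. For $\psi\in\R^{S_j}$, the strictly concave function $\langle\psi,p\rangle+\eps H(p)$ attains its maximum over $\Delta_j$ at the point
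\[
\Gamma_\eps(\psi)=\Big(e^{\psi_a/\eps}\Big/\sum_b e^{\psi_b/\eps}\Big)_{a\in S_j}.
\]

\begin{lemma}\label{euler}
The functional $J$ has a maximizer $f$. Put
\[
U=B-\frac1\eps\sum_l\big(F_l[f]-c_l\big)F_l,\qquad
\psi_j=\E\big(\nabla_jU(Tf)\mid W_j,X_j\big),
\]
where $\nabla_j$ is the gradient in the $j$-th variable. Then
\begin{equation}\label{EL}
f_j=\Gamma_\eps(T\psi_j).
\end{equation}
In particular, the coordinates of $f_j$ are bounded away from zero and have bounded derivatives of all orders in $x$.
\end{lemma}

\begin{proof}
The first two terms of $J$ are weakly continuous. The entropy term is concave and norm continuous, hence weakly upper semicontinuous. So a maximizer exists.

Replace $f_j$ by $f_j+t(g-f_j)$, where $g$ has values in $\Delta_j$ and $0<t<1$. The first two terms of $J$ change by
\[
t\,\E\langle\nabla_jU(Tf),T(g-f_j)\rangle+O(t^2)=t\,\E\langle T\psi_j,g-f_j\rangle+O(t^2).
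\]
By concavity, the last term changes by at least $t\eps\,\E(H(g)-H(f_j))$. Therefore $g=f_j$ maximizes $\E(\langle T\psi_j,g\rangle+\eps H(g))$, which gives \eqref{EL}. The last assertion holds because $\psi_j$ is bounded and $\eta<1$.
\end{proof}

Fix $v\in\R^N$. For $e\in\R^{d_j}$, let $\partial_e$ be the derivative in the direction of the $d_j\times N$ matrix $ev^*$. For $z\in\R^k$ put $h^z_j=\partial_{L_jz}f_j$. Define two quadratic forms on $\R^k$:
\[
\mathcal A(z)=\E\big\langle\Hess U(Tf)\,Th^z,Th^z\big\rangle,\qquad
\mathcal I(z)=\sum_{j=1}^n\E\sum_{a\in S_j}\frac{(h^z_{j,a})^2}{f_{j,a}} .
\]

\begin{lemma}\label{identity}
For every $v\in\R^N$ we have $\eps\,\Tr\mathcal I=\eta^2\,\Tr\mathcal A$.
\end{lemma}

\begin{proof}
Fix $j$ and $e\in\R^{d_j}$. The matrices $R_i=X_i-\Sigma_{ij}X_j$ are uncorrelated with $X_j$, so they are jointly independent of it. Thus $\psi_j(w,x)$ is the average of $\nabla_jU(Tf)$, with $X_i$ replaced by $\Sigma_{ij}x+R_i$, against a law that does not depend on $x$. Write $U_{ji}$ for the blocks of $\Hess U(Tf)$. Differentiating under the average, we get
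\begin{equation}\label{dpsi}
\partial_e\psi_j=\eta\sum_{i=1}^n\E\big(U_{ji}\,T\partial_{\Sigma_{ij}e}f_i\mid W_j,X_j\big).
\end{equation}
By \eqref{EL}, the difference $\eps\log f_{j,a}-T\psi_{j,a}$ does not depend on $a$. Apply $\partial_e$ to it, multiply by $\partial_ef_{j,a}$ and sum over $a$. The result is zero, because $\sum_a\partial_ef_{j,a}=0$. Hence, using \eqref{dpsi},
\begin{align*}
\eps\,\E\sum_a\frac{(\partial_ef_{j,a})^2}{f_{j,a}}
&=\E\langle\partial_eT\psi_j,\partial_ef_j\rangle
=\eta\,\E\langle\partial_e\psi_j,T\partial_ef_j\rangle\\
&=\eta^2\sum_{i=1}^n\E\big\langle U_{ji}\,T\partial_{\Sigma_{ij}e}f_i,\ T\partial_ef_j\big\rangle .
\end{align*}
Let $e$ run over an orthonormal basis of $\R^{d_j}$. The vectors $z=L_j^*e$ then form an orthonormal basis of $(\ker L_j)^\perp$, and $L_iz=\Sigma_{ij}e$. Also $h_j^z=0$ for $z\in\ker L_j$. So the sum over $e$ of the last identity is
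\[
\eps\,\Tr\Big(z\mapsto\E\sum_a\frac{(h^z_{j,a})^2}{f_{j,a}}\Big)
=\eta^2\,\Tr\Big(z\mapsto\sum_i\E\langle U_{ji}Th_i^z,Th_j^z\rangle\Big).
\]
It remains to sum over $j$.
\end{proof}

\begin{remark}
For scalar functions and maps of rank one, $\Tr\mathcal A$ is the mean value of the form $\Sigma\bullet\Hess U$ on the vector $(T\partial_vf_j)_j$. This is the expression that appears in \cite{IV1} as the derivative along the heat flow. Condition \eqref{conc} makes it nonpositive, and then Lemma \ref{identity} forces $f$ to be constant. Without \eqref{conc} we bound it by the second order condition at the maximizer.
\end{remark}

\begin{lemma}\label{reduction}
There is a subspace $V\subset\R^N$ of codimension at most $N_0$ such that $\partial_ef_j=0$ for all $v\in V$, all $j$ and all $e\in\R^{d_j}$.
\end{lemma}

\begin{proof}
Let $V$ be the set of those $v$ for which
\begin{equation}\label{orth}
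\E\langle\nabla_jF_l(Tf),T\partial_ef_j\rangle=0\qquad\text{for all } j,\ l \text{ and } e\in\R^{d_j}.
\end{equation}
This condition is linear in $v$ and in $e$, and it is void when $F_l$ does not depend on the $j$-th variable. So $V$ has codimension at most $N_0$.

Let $v\in V$ and $z\in\R^k$. The function $h_j^z$ is bounded and its coordinates sum to zero. By Lemma \ref{euler}, $f+th^z$ is therefore a tuple for small $|t|$. By \eqref{orth}, the derivative of each $F_l[f+th^z]$ vanishes at $t=0$. Consequently
\[
0\ge\frac{d^2}{dt^2}\Big|_{t=0}J(f+th^z)=\mathcal A(z)-\eps\,\mathcal I(z).
\]
Take the trace and apply Lemma \ref{identity}:
\[
\eps\,\Tr\mathcal I=\eta^2\,\Tr\mathcal A\le\eta^2\eps\,\Tr\mathcal I .
\]
Since $\mathcal I\ge0$ and $\eta<1$, we get $\mathcal I=0$. The maps $L_j$ are onto, so the lemma follows.
\end{proof}

These lemmas give the following theorem.

\begin{theorem}\label{general}
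Let $B,F_1,\dots,F_r\in C(\Delta)$ and $0<\eta\le1$, and let $N_0$ be given by \eqref{N0}. For every tuple $f^0$ in any dimension and every $\delta>0$, there is a tuple $g$ in dimension $N_0$ such that
\begin{equation}\label{approx}
B[g]\ge B[f^0]-\delta,\qquad |F_l[g]-F_l[f^0]|\le\delta\quad(l=1,\dots,r).
\end{equation}
If $\eta<1$, one can take $\delta=0$.
\end{theorem}

\begin{proof}
Let $\eta<1$ first. By uniform approximation we may assume that $B$ and the $F_l$ are polynomials, each $F_l$ involving the same variables as before. Put $c_l=F_l[f^0]$, and let $f$ maximize $J$ in the dimension of $f^0$. We have $0\le\sum_j\E H(f_j)\le\log|S|$ and $J(f)\ge J(f^0)\ge B[f^0]$. Therefore
\[
B[f]\ge B[f^0]-\eps\log|S|,\qquad
\sum_l\big(F_l[f]-c_l\big)^2\le2\eps\big(2\|B\|_\infty+\eps\log|S|\big).
\]
So $f$ satisfies \eqref{approx} if $\eps$ is small.

By Lemma \ref{reduction}, all the $f_j$ depend on $x$ only through $xP$, where $P$ is the orthogonal projection onto $V^\perp$. Multiplication on the right by an orthogonal $N\times N$ matrix preserves the law of $G$ and commutes with $T$. After such a rotation $f$ depends on at most $N_0$ columns, which gives $g$. Letting $\delta\to0$ and using weak compactness in dimension $N_0$, we obtain the case $\delta=0$.

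Now let $\eta=1$. Since $T_\tau f^0\to f^0$ in $L^2$ as $\tau\to1$, replacing $f^0$ by $T_\tau f^0$ changes all the functionals by at most $\delta$ for some $\tau<1$. Apply the first part with the parameter $\tau$ and call the result $\tilde g$. Then $g=T_\tau\tilde g$ satisfies \eqref{approx}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Clearly $\Lambda_N$ is nondecreasing in $N$. Take admissible $u_j$ in dimension $N$, and let $u_j^R$ be $\min(u_j,R)$ multiplied by the constant that restores the mean $m_j$. Then $Tu_j^R\to Tu_j$ almost everywhere as $R\to\infty$. By Fatou's lemma it suffices to consider bounded functions, say $0\le u_j\le R$.

Identify $[0,R]$ with a simplex with two vertices, and apply Theorem \ref{general} with $F_j(y)=y_j$. Here $N_0=D$. We get functions $0\le g_j\le R$ in dimension $D$ satisfying \eqref{approx}. Multiply $g_j$ by $m_j/\E g_j$, which is $1+O(\delta)$. The new functions are admissible. Since $B$ is uniformly continuous on $[0,2R]^n$, letting $\delta\to0$ gives $\E B(Tu_1,\dots,Tu_n)\le\Lambda_D(m)$.
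\end{proof}

\section{How to use the reduction}\label{use}

\subsection{Case $n=1$. Talagrand's inequality with the sharp constant}
Let $\gamma_N$ be the standard Gaussian measure. Let $\varphi$ and $\Phi$ be the density and the distribution function of $\gamma_1$. Fix $0<\eta<1$, and put $\sigma=\sqrt{1-\eta^2}$ and
\[
\omega(t)=\sup\Big\{\gamma_N(Tu>t):\ N\ge1,\ u\ge0,\ \int u\,d\gamma_N=1\Big\}.
\]
The Gaussian form of Talagrand's conjecture says that Markov's bound $\omega(t)\le1/t$ can be improved as $t\to\infty$. Bounds depending on $N$ were found in \cite{BBBOW}. Eldan and Lee \cite{EL} proved the conjecture by stochastic calculus. Lehec \cite{Leh} refined their argument to obtain the right order $1/(t\sqrt{\log t})$, with a constant $O(\sigma^{-2})$. On the line the problem is elementary; compare \cite{GMRS}.

\begin{theorem}\label{tal}
If $\sigma t>1$, then
\begin{equation}\label{talup}
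\omega(t)\le\big(1+(\sigma t)^{-1/\sigma^2}\big)\,\Phi\big(-\sqrt{2\log(\sigma t)}\big).
\end{equation}
For all $t>1$ we have $\omega(t)\le1/(\sigma t\sqrt{\log t})$. Moreover,
\[
\lim_{t\to\infty}t\sqrt{\log t}\;\omega(t)=\frac1{2\sqrt{\pi(1-\eta^2)}} .
\]
\end{theorem}

\begin{proof}
Apply Theorem \ref{main} to continuous functions $B\ge0$ that increase to the indicator of $(t,\infty)$. It shows that we may take $N=1$ in the definition of $\omega$.

Let $\xi$ have density $u\varphi$. By self-adjointness, $h=\varphi\, Tu$ is the density of $\eta\xi+\sigma Y$. Thus
\[
\sigma\sqrt{2\pi}\,h(x)=\E\, e^{-(x-\eta\xi)^2/(2\sigma^2)}\le1 .
\]
Put $x_0=\sqrt{2\log(\sigma t)}$, so that $t\varphi(x_0)=1/(\sigma\sqrt{2\pi})$. The closed set $E=\{h\ge t\varphi\}$ is then contained in $\{|x|\ge x_0\}$. Let $x_+$ and $x_-$ be the points of $E$ nearest to the origin on the positive and the negative side, omitting a side that $E$ does not meet. The ratio $\Phi(-x)/\varphi(x)$ is decreasing, so
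\[
\gamma_1(E)\le\sum_\pm\Phi(-|x_\pm|)\le\frac{\Phi(-x_0)}{\varphi(x_0)}\sum_\pm\frac{h(x_\pm)}{t}
=\Phi(-x_0)\sum_\pm\E\, e^{-(x_\pm-\eta\xi)^2/(2\sigma^2)} .
\]
Every point is at distance at least $x_0$ from one of $x_+$, $x_-$. So the last sum is at most $1+e^{-x_0^2/(2\sigma^2)}$, and \eqref{talup} follows.

If $t\ge\sigma^{-2}$, then $x_0^2\ge\log t$, and \eqref{talup} gives
\[
\omega(t)\le\frac{2\varphi(x_0)}{x_0}\le\frac{1}{\sigma t\sqrt{\log t}} .
\]
If $1<t<\sigma^{-2}$, then $\sigma^2\log t<1$, and the same bound follows from Markov's inequality.

For the lower bound, let the law of $\xi$ tend to the point mass at $x_0/\eta$. Then
\[
\frac{h(x_0+s)}{t\varphi(x_0+s)}\longrightarrow\exp\Big(x_0s-\frac{\eta^2s^2}{2\sigma^2}\Big),
\]
and the limit exceeds $1$ for $0<s<2x_0\sigma^2/\eta^2$. By Fatou's lemma,
\[
\omega(t)\ge\Phi(-x_0)-\Phi\big(-x_0(1+2\sigma^2/\eta^2)\big).
\]
As $t\to\infty$, this bound and \eqref{talup} are both asymptotic to $\varphi(x_0)/x_0\sim1/(2\sqrt\pi\,\sigma t\sqrt{\log t})$.
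\end{proof}

\subsection{Case of finitely many values. Sets, partitions and joint laws}
Let $\mathcal K_N$ be the set of laws of $(f_1(X_1),\dots,f_n(X_n))$, where $f_j:\R^{d_j\times N}\to S_j$ are measurable. A tuple $f$ with values in the simplices describes randomized functions. Its output law is
\begin{equation}\label{law}
M(f)_s=\E\prod_{j=1}^n f_{j,s_j},\qquad s\in S .
\end{equation}

Randomization gives no new laws when $N\ge1$. Indeed, by the theorem of Dvoretzky, Wald and Wolfowitz \cite{DWW}, a simplex-valued function on a nonatomic space can be replaced by a vertex-valued one without changing its integrals against finitely many given integrable functions. With the other functions fixed, \eqref{law} is a finite list of such integrals of $f_j$. So we can make this replacement for one $j$ at a time.

\begin{theorem}\label{laws}
Suppose that $\Sigma$ is nonsingular.
\begin{itemize}
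\item[(a)] For $N\ge D|S|$ the set $\mathcal K_N$ is compact and does not depend on $N$.
\item[(b)] Prescribe the law of each $f_j(X_j)$, and let $b:S\to\R$. Then the supremum of $\E\,b(f_1(X_1),\dots,f_n(X_n))$ over all dimensions is attained in dimension $\sum_jd_j(|S_j|-1)$.
\end{itemize}
For singular $\Sigma$, the closure of $\mathcal K_N$ does not depend on $N\ge D|S|$.
\end{theorem}

\begin{proof}
For $\eta<1$ close to $1$ we can write $\Sigma=\eta^2\Sigma'+(1-\eta^2)I$, where $\Sigma'$ is positive semidefinite and has identity diagonal blocks. Then $X_j=\eta X_j'+\sqrt{1-\eta^2}\,Y_j$, where $X'$ corresponds to $\Sigma'$ and the $Y_j$ are independent. Hence $M(f)_s=F_s[f]$, where $F_s(y)=\prod_jy_{j,s_j}$ and the bracket is computed for $X'$ and $T_\eta$. In particular $M$ is weakly continuous, so $\mathcal K_N$ is compact.

For (a), apply Theorem \ref{general} with $\delta=0$, $B=0$ and the constraints $F_s$. For (b), take $B=\sum_sb(s)F_s$. As constraints take, for each $j$, all but one of the coordinates $y_{j,a}$. In both cases remove the randomization as above. For singular $\Sigma$, apply Theorem \ref{general} to $X$ with $\eta=1$.
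\end{proof}

For example, let all $d_j=1$ and $|S_j|=2$, and let $\Sigma$ be any nonsingular correlation matrix. Among sets $E_j$ of given Gaussian measures, in all dimensions, the largest and the smallest probability of any Boolean combination of the events $X_j\in E_j$ are attained by subsets of $\R^n$.

\subsection{Case $k=1$. The number of variables cannot be lowered}
Let $n\ge2$, $X_1=\dots=X_n$ and $\eta<1$. Consider functions $0\le f_j\le1$ with the constraints $\E f_j=1/2$. Here $N_0=n$. Put
\[
B_0(y)=\sum_j(y_j-\tfrac12)^2,\qquad B_1(y)=-\sum_{i<j}(y_i-\tfrac12)^2(y_j-\tfrac12)^2 .
\]
We claim that for $B=B_0+\delta B_1$, with small $\delta>0$, dimension $n-1$ is not enough.

The functional $B_0[f]$ is strictly convex, so its maximizers are indicator functions. By Borell's theorem and its equality case \cite{Bo,MN}, they are exactly the tuples of half-spaces through the origin. Let $v_j$ be their unit normals. Then $(Tf_j-\frac12)^2=\phi(\langle v_j,x\rangle)$, where $\phi$ is even and not constant. If $\phi_l$ are its normalized Hermite coefficients, then
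\[
B_1[f]=-\sum_{i<j}\sum_{l\ge0}\phi_{2l}^2\,\langle v_i,v_j\rangle^{2l}.
\]
This is largest exactly when the $v_j$ are pairwise orthogonal. Let $(\beta_0,\beta_1)$ be the values of $B_0$ and $B_1$ for such a tuple in dimension $n$.

In dimension $n-1$ the pairs $(B_0[f],B_1[f])$ form a compact set. On it $B_0\le\beta_0$, and equality forces $B_1<\beta_1$. So $B_0\le\beta_0-c$ on the part where $B_1\ge\beta_1$, for some $c>0$. For small $\delta$ we conclude that $B_0+\delta B_1<\beta_0+\delta\beta_1$ on the whole set, as claimed.

\subsection{Case of finite probability spaces}\label{secfinite}
Let $Z=(Z_1,\dots,Z_n)$ take finitely many values, with each $Z_j$ nonconstant. Let $Z^1,Z^2,\dots$ be independent copies of $Z$. Denote by $\mathcal K_N(Z)$ the set of joint laws of the variables $f_j(Z_j^1,\dots,Z_j^N)\in S_j$, $j=1,\dots,n$. The problem of non-interactive simulation is to describe the closure of $\bigcup_N\mathcal K_N(Z)$. We assume the following.
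\begin{itemize}
\item[(C)] For each $j$, no nonconstant function of $Z_j$ is almost surely equal to a function of the variables $Z_i$, $i\ne j$.
\end{itemize}
This holds, for instance, if $Z$ has full support in a product set.

\begin{theorem}\label{finite}
Assume \textup{(C)}. There are $\alpha>0$, depending only on the law of $Z$, and $K<\infty$, depending also on $S$, such that for all $N$ and $N'$ every element of $\mathcal K_{N'}(Z)$ lies within distance $KN^{-\alpha}$ of $\mathcal K_N(Z)$.
\end{theorem}

\begin{proof}
Implied constants depend only on $S$ and the law of $Z$. Let $\chi_j$ be the vector formed by an orthonormal basis of the mean zero functions of $Z_j$. Let $\Sigma$ be the covariance matrix of $\chi(Z)=(\chi_1(Z_1),\dots,\chi_n(Z_n))$, and let $D$ be its size. By (C), $\Sigma$ is nonsingular. By (C) again, there is $\rho\in(0,1)$ such that conditional expectation on $Z_j$ has norm at most $\rho$ on the mean zero functions of $(Z_i)_{i\ne j}$, for every $j$.

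Every function of $Z_j^1,\dots,Z_j^{N'}$ has an orthogonal expansion $P=\sum_IP_I$ over $I\subset\{1,\dots,N'\}$. Here $P_I$ is a multilinear form in the vectors $\chi_j(Z_j^t)$, $t\in I$. Let $\lambda$ be the smallest mass of an atom of any $Z_j$. Choose $q\in(2,3]$ so close to $2$ that
\[
(q-1)^{-1/2}\lambda^{1/2-1/q}\ge\sqrt\rho .
\]
We use the hypercontractivity theorems \cite[Chapters 10 and 11]{OD}. For $0<\tau\le(q-1)^{-1/2}\lambda^{1/2-1/q}$, the operator $h\mapsto\tau h+(1-\tau)\E h$ on functions of $Z_j$ is a contraction from $L^2$ to $L^q$. So is $T_\tau$ in Gauss space, and so are tensor products of these operators. With $\tau=\sqrt\rho$ this gives
\begin{equation}\label{hyper}
\|P\|_q^2\le\sum_I\rho^{-|I|}\|P_I\|_2^2 ,
\end{equation}
also when some of the vectors $\chi_j(Z_j^t)$ are replaced by independent standard Gaussian vectors.

Fix $M^0\in\mathcal K_{N'}(Z)$, an integer $L\ge2$, and $\eps\in(0,1)$.

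\emph{Step 1. Regularization.} Among simplex-valued functions of $N'$ samples, let $f$ maximize
\[
-\tfrac12|M(f)-M^0|^2+\eps\sum_j\E H(f_j),
\]
with $M(f)$ defined by \eqref{law}. Comparison with the functions that give $M^0$ shows that $|M(f)-M^0|=O(\sqrt\eps)$. The first order condition, derived as in Lemma \ref{euler}, is $f_j=\Gamma_\eps(\Psi_j)$, where
\[
\Psi_{j,a}=\E\Big(\sum_{s:\,s_j=a}\big(M^0-M(f)\big)_s\prod_{i\ne j}f_{i,s_i}\ \Big|\ Z_j^1,\dots,Z_j^{N'}\Big).
\]
The function under the expectation is bounded by $1$ and involves only the $Z_i^t$ with $i\ne j$. The conditional expectation is a tensor power of the one for a single sample. Hence
\[
\sum_I\rho^{-2|I|}\|(\Psi_{j,a})_I\|_2^2\le1 .
\]
Put
\[
b_t=\sum_{j,a}\sum_{I\ni t}\rho^{-|I|}\|(\Psi_{j,a})_I\|_2^2 .
\]
Since $|I|\rho^{|I|}$ is bounded, $\sum_tb_t=O(1)$. Let $\mathcal J$ consist of the $L$ indices with the largest $b_t$, or of all indices if $N'\le L$. Then $b_t=O(1/L)$ for $t\notin\mathcal J$.

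\emph{Step 2. Passage to Gaussians.} We use Lindeberg's method, as in the invariance principle of \cite{MOO,Mos}. We have $M(f)_s=\E\,\Theta_s(\Psi)$, where $\Theta_s(\psi)=\prod_j\Gamma_\eps(\psi_j)_{s_j}$. The derivatives of $\Theta_s$ of order $l\le3$ are $O(\eps^{-l})$. So for an increment $V$, the error of its second order Taylor polynomial is
\[
O\big(\min(|V/\eps|^2,|V/\eps|^3)\big)=O\big(|V/\eps|^q\big).
\]
For each $t\notin\mathcal J$ in turn, replace $\chi(Z^t)$ in the polynomials $\Psi_{j,a}$ by an independent centered Gaussian vector with covariance $\Sigma$. At step $t$, let $V$ be the sum of the terms of $\Psi$ with $t\in I$. Given the other samples, $\Psi-V$ is fixed and $V$ is linear in the vector being replaced. So the mean of the Taylor polynomial at $\Psi-V$ does not change. By \eqref{hyper}, $\E|V|^q=O(b_t^{q/2})$ both before and after the replacement. The total change of the output law is therefore
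\[
O\Big(\eps^{-q}\sum_{t\notin\mathcal J}b_t^{q/2}\Big)=O\big(\eps^{-3}L^{1-q/2}\big).
\]
The functions $\Gamma_\eps(\Psi_j)$ now form a tuple in Gauss space, with side information $W_j=(Z_j^t)_{t\in\mathcal J}$.

\emph{Step 3. Reduction of the dimension.} Apply Theorem \ref{general} to this tuple, as in the proof of Theorem \ref{laws}(a). We obtain a tuple $g$ with the same side information and exactly the same output law, in dimension $N_0=D|S|$. This dimension does not depend on $L$ or $N'$.

\emph{Step 4. Return to $Z$.} For $0<\kappa<1$, replace $g_j$ by $T_{\sqrt{1-\kappa}}\,g_j$. For the output law this is the same as replacing $\Sigma$ by $(1-\kappa)\Sigma+\kappa I$. Since $\Sigma$ is nonsingular and $N_0$ is fixed, the two Gaussian laws are at total variation distance $O(\kappa)$. The products in \eqref{law} now have third derivatives $O(\kappa^{-3/2})$, uniformly in the side information.

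Replace each of the $N_0$ Gaussian columns by $L^{-1/2}$ times a sum of $L$ fresh copies of $\chi(Z)$. By Lindeberg's method the error is $O(\kappa^{-3/2}L^{-1/2})$. With $\kappa=L^{-1/5}$, this step costs $O(L^{-1/5})$.

\emph{Step 5. Removal of the randomization.} Reserve for each $j$ a separate block of $L$ fresh samples. The atoms of the $j$-th components of this block have mass at most $(1-\lambda)^L$. So every point of $\Delta_j$ is within $O((1-\lambda)^L)$ of the law of some function of these components. The blocks are independent of each other and of the samples used before. Thus they can replace the randomization, with error $O((1-\lambda)^L)$.

We have used at most $(1+N_0+n)L$ samples, and the total error is
\[
O\big(\sqrt\eps+\eps^{-3}L^{1-q/2}+L^{-1/5}\big).
\]
Take $\eps=L^{-(q-2)/7}$ and $L=\lfloor N/(1+N_0+n)\rfloor$. This proves the theorem with $\alpha=(q-2)/14$; small values of $N$ are absorbed in $K$.
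\end{proof}

\begin{remark}
For $n=2$ the theorem needs no assumption. If (C) fails, then $Z_1$ and $Z_2$ determine a common nonconstant variable. Its copies give every law on $S$ with an error exponentially small in $N$. For $n\ge3$, sources that violate (C) are not covered.
\end{remark}

\end{document}
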